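# The Bai–Yin law and optimal covariance estimation from one-dimensional moments

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study independent samples from a random vector about which only the norm and a few moments of the one-dimensional marginals are known. For isotropic thin-shell vectors with $q>2$ bounded moments, we prove the Marchenko–Pastur law and convergence of the smallest eigenvalue. We also find the exact worst-case limit of the largest eigenvalue, for every $q$ and every aspect ratio. For arbitrary vectors with a fourth moment, we prove a dimension-free covariance bound with no logarithms and leading constant $2+\varepsilon$. It gives the rate $\sqrt{d/n}$ for vectors of norm $O(\sqrt d)$ under any $q>2$. For tensors of order $p$, the corresponding threshold is exactly $q>2p-2$.

## 1. Introduction

Let $X_1,\dots,X_n$ be independent copies of a random vector $X\in\mathbb R^d$. Write
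$$\Sigma=\mathbb E XX^\top,\qquad \widehat\Sigma=\frac1n\sum_iX_iX_i^\top,\qquad r=\frac{\operatorname{tr}\Sigma}{\|\Sigma\|},\qquad L_q=\sup_{|v|=1}(\mathbb E|\langle X,v\rangle|^q)^{1/q}.$$
For $p\ge2$, let $\phi(u)=|u|^p$; for integer $p$ we also allow $\phi(u)=u^p$. Put
$$\mathrm{Err}_p=\mathbb E\sup_{|v|\le1}\Big|\frac1n\sum_i\phi(\langle X_i,v\rangle)-\mathbb E\phi(\langle X,v\rangle)\Big|.$$
For $\phi(u)=u^p$ this is the operator-norm error of $\frac1n\sum_i X_i^{\otimes p}$. In particular, $\mathrm{Err}_2=\mathbb E\|\widehat\Sigma-\Sigma\|$.

We say that $X$ satisfies *$L^q$–$L^2$ equivalence* if $\|\langle X,v\rangle\|_{L^q}\le\kappa\|\langle X,v\rangle\|_{L^2}$ for all $v$. Then $L_q^2\le\kappa^2\|\Sigma\|$, and Minkowski's inequality gives $(\mathbb E|X|^q)^{2/q}\le\kappa^2\|\Sigma\|r$.

### Previous results

**Spectral edges.** For i.i.d. standardized coordinates with a fourth moment and $d/n\to y\le1$, the extreme eigenvalues converge to $(1\pm\sqrt y)^2$ [YBK, BY]. Chafaï and Tikhomirov [CT] allow dependent coordinates, assuming tail bounds for $|PX|^2$ above its mean for all orthogonal projections $P$. Recent local laws and edge universality theorems [MM, CL] also assume concentration of quadratic forms. The universality principle of [BvH] needs summands that are small compared with the sum, which fails for $X_iX_i^\top$ when $n\asymp d$.

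**Covariance estimation.** The rate $\sqrt{r/n}$ is known for sub-Gaussian [KL] and log-concave [ALPT, Z] vectors. For isotropic vectors with $|X|=O(\sqrt d)$, Rudelson [R] proved the rate $\sqrt{d\log d/n}$. Vershynin [V2] conjectured that $n=O(d)$ suffices when $L_q=O(1)$, and remarked that a loss in the exponent $1/2$ may be inevitable. Tikhomirov [T] proved the conjecture for every $q>2$. His rate is $\sqrt{d/n}$ for $q>4$, and $(d/n)^{1-2/q}\log^4(en/d)$ for $2<q\le4$. The logarithm-free, dimension-free versions [AZ, JMSW] require $q>4$.

**Tensors.** Zhivotovskiy [Z] obtained the rate $\sqrt{r/n}$ for sub-Gaussian and log-concave vectors when $n\gtrsim r^{p-1}$. The optimal sub-Gaussian rate is $\|\Sigma\|^{p/2}(\sqrt{r/n}+r^{p/2}/n)$ [ACS, AV]. For $|X|=O(\sqrt d)$, Guédon and Rudelson [GR] showed that $O(d^{p/2}\log d)$ samples suffice if $L_p=O(1)$. Vershynin [V1] removed the logarithm for $p>2$ assuming $L_{4p}=O(1)$.

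### New results

**Theorem 1 (spectral edges).** Let $d,n\to\infty$ with $d/n\to y\in(0,\infty)$. Suppose that $\Sigma=I$, that $L_q=O(1)$ for a fixed $q>2$, and that
$$d\,\mathbb P\big(\big||X|^2/d-1\big|>\eta\big)\to0\qquad\text{for every }\eta>0.$$
Put $j=\lfloor q/(q-2)\rfloor$ and
$$\Lambda=\begin{cases}(1+\sqrt y)^2,&(j-1)\sqrt y\le1,\\ jy+\dfrac j{j-1},&(j-1)\sqrt y>1.\end{cases}$$

1. In probability, the spectral distribution of $\widehat\Sigma$ converges to the Marchenko–Pastur law, and $\lambda_{\min}(\widehat\Sigma)\to(1-\sqrt y)_+^2$.
2. With probability tending to one, $(1+\sqrt y)^2-o(1)\le\lambda_{\max}(\widehat\Sigma)\le\Lambda+o(1)$. If the variables $\langle X,v\rangle^4$ are uniformly integrable over $d$ and unit $v$, one may take $j=1$.
3. For every $q$ and $y$, some such sequence of distributions has $\liminf\mathbb P(\lambda_{\max}(\widehat\Sigma)>\Lambda-\eta)>0$ for all $\eta>0$.

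So the Bai–Yin law holds for this entire class **if and only if** $\lfloor 2/(q-2)\rfloor^2y\le1$. This covers every $y$ when $q>4$, every $y\le1$ when $q>3$, and $y\le(q/2-1)^2$ for any $q>2$. No quadratic form other than $|X|^2$ is assumed to concentrate. Staircase transitions were recently found in the specific model of heavy-tailed sample correlation matrices [LLLXZ].

**Theorem 2 (arbitrary distributions).** If $\mathbb E|X|^4<\infty$, then for all $n$ and $\varepsilon\in(0,1)$,
$$\mathbb E\|\widehat\Sigma-\Sigma\|\le(2+\varepsilon)\sqrt{\frac{\|\mathbb E|X|^2XX^\top\|}{n}}+C_\varepsilon\left(\frac{L_4^{2-2\varepsilon}(\mathbb E|X|^4)^{\varepsilon/2}}{\sqrt n}+\frac{\mathbb E\max_i|X_i|^2}{n}\right).$$

Standard Gaussian vectors with $1\ll d\ll n$ show that the constant $2$ is optimal.

**Theorem 3 (moment thresholds).** Let $p\ge2$. The following hold with constants depending only on $p$ and $q$.

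(a) If $|X|\le M$ and $q>2p-2$, then $\mathrm{Err}_p\lesssim L_q^{p-1}M/\sqrt n+M^p/n$.

(b) If $|X|\le M$ and $q>p$, then $\mathrm{Err}_p\lesssim\sqrt{L_q^pM^p/n}+M^p/n$.

(c) For every $X$,
$$\mathrm{Err}_p\lesssim\frac{L_{2p}^{p-1}(\mathbb E|X|^{2p})^{1/(2p)}}{\sqrt n}+\frac{\mathbb E\max_i|X_i|^p}{n}.$$

(d) Under $L^q$–$L^2$ equivalence with $2<q\le4$,
$$\mathrm{Err}_2\lesssim\kappa^2\|\Sigma\|(r/n)^{1-2/q}+\mathbb E\max_i|X_i|^2/n.$$

Part (a) is false for $q=2p-2$, and part (b) is false for $q=p$.

For $p=2$ and $M=O(\sqrt d)$, part (a) improves Tikhomirov's exponent $1-2/q$ to $1/2$. Part (b) lowers Vershynin's $4p$ moments to the exact threshold. Part (d) removes the factor $\log^4$, is dimension-free, and includes $q=4$. With Paouris's inequality, part (c) gives the optimal sub-Gaussian tensor rate for centered log-concave vectors and every $n$.

**Method.** We use the barrier idea of [BSS, SV], with a matrix-valued barrier that moves so that the whole resolvent $R_t$ is a martingale; compare the characteristic flow in [SW]. Earlier barrier arguments fix $R$ and need $X^\top RX$ to concentrate in $X$. We fix $x$ and show that $x^\top R_tx$ concentrates in $R_t$. Its jumps involve only one-dimensional marginals. The use of a graph of large inner products comes from [T]. For $p>2$ we use the variational method of Catoni, as applied to tensors in [Z, A], at many scales.

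## 2. The resolvent martingale

Let $\nu$ be a nonzero finite measure on $\mathbb R^d\setminus\{0\}$. In applications it is $n$ times the law of a multiple of $X$, with any atom at $0$ removed. Let $N$ be a Poisson process on $[0,1]\times\mathbb R^d$ with intensity $dt\,d\nu$, and let $\widetilde N=N-dt\,d\nu$. Define
$$V=\int|x|^2xx^\top d\nu,\qquad\rho^2=\operatorname{tr}V,$$
$$\omega^2=\sup_{|v|=1}\int\langle x,v\rangle^4d\nu,\qquad\pi(a)=\sup_{|v|=1}\nu\{|\langle x,v\rangle|>a\}.$$

Fix $s\in\{-1,1\}$ and $K\ge1$. In this section we assume that $|x|\le K$ for $\nu$-almost all $x$ and that $\|V\|\le K$.

A *cutoff* is a continuous function $\chi=\chi_t(R,x)\in[0,1]$, locally Lipschitz in $R\succ0$ uniformly in $(t,x)$, such that
$$\chi>0\quad\Longrightarrow\quad1-s\,x^\top Rx\ge1/K\ \text{ and }\ |Rx|\le K|x|.\tag{2.1}$$
Set
$$w=\frac{s\chi}{1-s\chi\,x^\top Rx},\qquad J=w\,Rxx^\top R.$$
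Where $\chi>0$, we have $|w|\le(1-s\,x^\top Rx)^{-1}\le K$. For a matrix $Q$ with $K^{-1}I\preceq Q\preceq I$, consider
$$R_t=Q+\int_0^t\!\!\int J\,d\widetilde N.$$
Integrands are always evaluated at the left limit of $R$.

**Lemma 4.** This equation has a positive definite solution on $[0,1]$, and
$$s\int\chi\,xx^\top dN\preceq Q^{-1}+\int_0^1\!\!\int w\,xx^\top d\nu\,dt.\tag{2.2}$$
For every integer $k\ge1$, $\ \mathbb E\|R_t\|^{2k}\le C_{K,k}(1+\rho^2)$.

*Proof.* Between atoms of $N$, the equation is the locally Lipschitz ODE $\dot R=-RHR$, where $H=\int w\,xx^\top d\nu$. Equivalently, $\frac d{dt}R^{-1}=H$. By (2.1), both $R$ and $R^{-1}$ move at bounded speed, so the solution stays in the positive definite cone.

At an atom, the Sherman–Morrison formula gives $(R+J)^{-1}=R^{-1}-s\chi\,xx^\top$. This matrix is positive definite by (2.1). Thus $R_1^{-1}$ is the right side of (2.2) minus the left side, which proves (2.2). The jumps are bounded, so $\sup_t\|R_t\|$ has all moments.

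Put $Y=R-Q$ and $m=2k$. Write $J=\pm zz^\top$ with $z=\sqrt{|w|}Rx$, so that $|z|\le C|x|\le C'$. The expression
$$\operatorname{tr}(Y+J)^m-\operatorname{tr}Y^m-m\operatorname{tr}(Y^{m-1}J)$$
is a sum of at most $2^m$ terms $\pm\prod_{i=1}^lz^\top Y^{a_i}z$, with $l\ge2$ and $\sum a_i=m-l$. By Hölder's inequality for the spectral measure of $Y$, each term is at most
$$|z|^{2l-2}z^\top|Y|^{m-l}z\le C|z|^2z^\top(I+Y^{m-2})z.$$
Moreover,
$$\int|z|^4d\nu\le C\rho^2,\qquad\int|z|^2zz^\top d\nu\preceq CRVR\preceq2C(QVQ+KY^2).$$
Since $Y^{m-2}\preceq I+Y^m$, we have $\operatorname{tr}(Y^{m-2}QVQ)\le\rho^2+K\operatorname{tr}Y^m$. Itô's formula therefore gives
$$\tfrac d{dt}\mathbb E\operatorname{tr}Y_t^m\le C(\rho^2+\mathbb E\operatorname{tr}Y_t^m).$$
Grönwall's inequality finishes the proof. ∎

We need a standard martingale inequality of Fuk–Nagaev type.

**Lemma 5.** Let $f$ be bounded and predictable, and let $W=\int_0^1\!\int f^2d\nu\,dt$. For $a,b,\delta>0$,
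$$\mathbb P\Big(\sup_t\int_0^t\!\!\int f\,d\widetilde N\ge\delta\Big)\le\mathbb P(W>b)+\mathbb E\int_0^1\nu\{f>a\}\,dt+\Big(\frac{eb}{a\delta}\Big)^{\delta/a}.$$

*Proof.* The middle term bounds the probability that some atom has $f>a$. If there is no such atom, the martingale is at most $M_t=\int_0^t\!\int f1_{f\le a}\,d\widetilde N$. For $\lambda>0$, the process
$$\exp\Big(\lambda M_t-\frac{e^{\lambda a}-1-\lambda a}{a^2}\int_0^t\!\!\int f^2\Big)$$
is a supermartingale. Apply the maximal inequality with $e^{\lambda a}=1+a\delta/b$. ∎

Now fix $\gamma,\delta\in(0,1)$ and a matrix $B$ with $K^{-1}I\preceq B\preceq KI$. For $v\ne0$, define
$$\Delta_t(R,v)=\max\left\{\frac{|v^\top(R-Q)v|}{|v|^2},\ (1-\gamma t)\frac{v^\top RBRv}{v^\top QBQv}-1\right\}$$
and $\tau_v=\inf\{t\le1:\Delta_t(R_t,v)>\delta\}$, with $\inf\emptyset=\infty$.

**Lemma 6.** Let $T\le1$ be a stopping time such that, for $t<T$,
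$$\int w^2\,(x^\top RBRx)\,xx^\top d\nu\preceq\frac\gamma{1-\gamma t}B.\tag{2.3}$$
For every integer $k\ge1$ there are $C,a>0$, depending only on $K,\gamma,\delta,k$, such that for all $v\neq0$,
$$\mathbb P(\tau_v\le T)\le C\big((1+\rho^2)\omega^k+\pi(a)\big).$$

*Proof.* Assume $|v|=1$ and stop at $\tau_v\wedge T$. Up to that time, $|R_{t-}v|\le C$.

The process $v^\top(R_t-Q)v$ is the $\widetilde N$-integral of $f_1=w\langle x,Rv\rangle^2$. The process $(1-\gamma t)v^\top R_tBR_tv$ has drift
$$(1-\gamma t)\int w^2(x^\top RBRx)\langle x,Rv\rangle^2d\nu-\gamma\,v^\top RBRv,$$
which is nonpositive by (2.3). Its martingale part has integrand
$$f_2=(1-\gamma t)\big(2w\langle x,Rv\rangle\langle x,RBRv\rangle+w^2\langle x,Rv\rangle^2x^\top RBRx\big).$$
If $\tau_v\le T$, then the stopped integral of one of $f_1,-f_1,f_2$ reaches $\delta'=\delta K^{-3}$.

By (2.1) and the inequality $\int\langle x,u\rangle^2\langle x,u'\rangle^2d\nu\le\omega^2|u|^2|u'|^2$,
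$$|f_i|\le C|\langle x,Rv\rangle|,\qquad\int f_i^2d\nu\le C\omega^2(1+\|R\|^2).\tag{2.4}$$
Apply Lemma 5 at level $\delta'$, with jump threshold $\delta'/k$ and $b=\omega$. The first term is at most $C(1+\rho^2)\omega^k$, by Lemma 4 and Markov's inequality for $W^k$. The second is at most $\pi(a)$ for a suitable $a$. The third is at most $C\omega^k$. ∎

## 3. Covariance bounds

The next inequality has the form of Lehner's variational bounds for free sums [L].

**Proposition 7.** Let $\varepsilon\in(0,1/2)$ and $s=\pm1$. Suppose that $\|V\|\le1/\varepsilon$, and that $|x|^2\le1/\varepsilon$ and $1-s|x|^2\ge\varepsilon$ for $\nu$-almost all $x$. Then there is a predictable weight $\chi_t(x)\in[0,1]$ such that, almost surely,
$$s\int\chi\,xx^\top d\widetilde N\preceq(1+2\varepsilon)I+\int\frac{|x|^2}{1-s|x|^2}xx^\top d\nu.\tag{3.1}$$
For every $k$ there are $C,a>0$, depending only on $\varepsilon$ and $k$, such that for all $t,x$,
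$$\mathbb P(\chi_t(x)<1)\le C\big((1+\rho^2)\omega^k+\pi(a)\big).\tag{3.2}$$

*Proof.* **The starting point.** For $0\preceq Q\preceq I$, put
$$\Psi(Q)=\int\frac{x^\top Qx}{1-s\,x^\top Qx}xx^\top d\nu.$$
This map is continuous and order preserving, and $0\preceq\Psi(Q)\preceq\varepsilon^{-2}I$. Hence the map
$$Q\mapsto\big((1+\varepsilon)I+\Psi(I)-\Psi(Q)\big)^{-1}$$
is order preserving, and its iterates starting from $I$ decrease to a fixed point $Q$. Set
$$B=Q^{-1}-I=\varepsilon I+\Psi(I)-\Psi(Q),\qquad\gamma=(1+\varepsilon^3)^{-1/2}.$$
Then $\varepsilon I\preceq B\preceq(\varepsilon+\varepsilon^{-2})I$, so $B-\varepsilon I\preceq\gamma^2B$.

Write $\alpha=x^\top Qx$ and $b=|x|^2$, so that $\alpha\le b$. By Cauchy–Schwarz,
$$x^\top QBQx=\alpha-|Qx|^2\le\alpha(b-\alpha)/b.$$
Since $\frac\alpha{1-s\alpha}\le\frac b{1-sb}$, it follows that
$$\frac{x^\top QBQx}{(1-s\alpha)^2}\le\frac{b-\alpha}{(1-sb)(1-s\alpha)}=\frac b{1-sb}-\frac\alpha{1-s\alpha}.$$
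Integrating gives
$$\int\frac{x^\top QBQx}{(1-s\,x^\top Qx)^2}xx^\top d\nu\preceq\Psi(I)-\Psi(Q)\preceq\gamma^2B.\tag{3.3}$$

**The cutoff.** Choose $\delta\le\varepsilon^4/4$ so small that $(1+2\delta)(1-2\delta/\varepsilon^2)^{-2}\le1/\gamma$. Let
$$\chi_t(R,x)=\min\{1,(2-\Delta_t(R,x)/\delta)_+\}.$$
Write $\xi=x^\top Rx$. Where $\chi>0$, we have $|\xi-\alpha|\le2\delta|x|^2$, and
$$1-s\xi\ge(1-2\delta/\varepsilon^2)(1-s\alpha)\ge\frac\varepsilon2,\qquad x^\top RBRx\le\frac{1+2\delta}{1-\gamma t}x^\top QBQx.$$
Thus the assumptions of Section 2 hold with $K=K(\varepsilon)$. By (3.3), condition (2.3) holds with $T=1$. For the weight $\chi_t(x)=\chi_t(R_{t-},x)$, the event $\chi_t(x)<1$ implies $\tau_x\le1$. Lemma 6 now gives (3.2).

Finally, $w-s\chi$ vanishes where $\chi=0$. Elsewhere,
$$w-s\chi=\frac{\chi^2\xi}{1-s\chi\xi}\le\frac\xi{1-s\xi}\le\frac\alpha{1-s\alpha}+\frac{4\delta}{\varepsilon^2}|x|^2.$$
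By (2.2), the left side of (3.1) is therefore at most $Q^{-1}+\Psi(Q)+\varepsilon I=(1+2\varepsilon)I+\Psi(I)$. ∎

**Truncation.** Suppose $M^p\ge2\mathbb E\max_i|X_i|^p$. Then $\mathbb P(\max_i|X_i|\le M)\ge1/2$. Considering the events that exactly one $|X_i|$ exceeds $M$, we get
$$n\,\mathbb E|X|^p1_{|X|>M}\le2\,\mathbb E\max_i|X_i|^p\le M^p.\tag{3.4}$$
So replacing $X$ by $X1_{|X|\le M}$ changes $\mathrm{Err}_p$ by at most $2M^p/n$.

**Proof of Theorem 2.** By (3.4), it suffices to treat a nonzero $X$ with $|X|\le M$, and with $M^2$ in place of $\mathbb E\max_i|X_i|^2$. Put $\eta=\varepsilon/6$ and $u=(\mathbb E|X|^4)^{1/2}/L_4^2\ge1$. For a large constant $A=A(\varepsilon)$, set
$$z=\sqrt{n\|\mathbb E|X|^2XX^\top\|}+A\big(\sqrt n\,L_4^2u^\varepsilon+M^2\big).$$
Let $x_i=X_i/\sqrt z$, and let $\nu$ be $n$ times their law. Then
$$\|V\|\le1,\qquad|x|^2\le1/A,\qquad\omega\le u^{-\varepsilon}/A,\qquad\rho\le u.$$

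Apply Proposition 7 with parameter $\eta$ and $k=\lceil4/\varepsilon\rceil$, once for each sign. For large $A$ we have $\pi(a)=0$, and the right side of (3.1) is at most $(2+4\eta)I$. The discarded part is controlled by the Itô isometry and (3.2):
$$\mathbb E\Big\|\int(1-\chi)xx^\top d\widetilde N\Big\|_F^2\le C\rho^2(1+\rho^2)\omega^k\le2CA^{-k}.$$

Put $\Gamma=\mathbb Ex_1x_1^\top$ and $Z_l=\sum_{i\le l}(x_ix_i^\top-\Gamma)$. Let $m$ be an independent Poisson variable with mean $n$. Then $\int xx^\top d\widetilde N$ has the law of $Z_m+(m-n)\Gamma$, and $\mathbb E|m-n|\,\|\Gamma\|\le\sqrt n\|\Gamma\|\le\omega$. Hence, for large $A$,
$$\mathbb E(\|Z_m\|-2-4\eta)_+\le\eta.$$
By Jensen's inequality, $\mathbb E(\|Z_l\|-2-4\eta)_+$ is nondecreasing in $l$. Since $\mathbb P(m\ge n)\ge1/2$, we obtain $\mathbb E\|Z_n\|\le2+6\eta$. Multiply by $z/n$. ∎

**Proof of Theorem 3 for $p=2$.** Parts (a) and (b) coincide, and we may assume $q\le4$. They follow from Theorem 2 with $\varepsilon=1-2/q$, because $L_4^4\le L_q^qM^{4-q}$. Part (c) follows from Theorem 2 with $\varepsilon=1/2$ and Cauchy–Schwarz.

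For (d), put $L^2=\kappa^2\|\Sigma\|$ and truncate at $M^2=2\mathbb E\max_i|X_i|^2$. By Hölder's inequality, the truncated vector satisfies
$$L_4^4\le L^qM^{4-q},\qquad\mathbb E|X|^4\le L^qM^{4-q}r^{q/2},\qquad\|\mathbb E|X|^2XX^\top\|\le L^qM^{4-q}r^{q/2-1}.$$
With $\varepsilon=1-2/q$, the first two terms in Theorem 2 are at most a constant times
$$(M^2/n)^{1-q/4}\big(L^2(r/n)^{1-2/q}\big)^{q/4}\le M^2/n+L^2(r/n)^{1-2/q}.\qquad∎$$

*Remark.* These bounds also apply to i.i.d. positive semidefinite matrices $A$ of any rank. Diagonalize $A=\sum_l\lambda_lu_lu_l^\top$ and put $X=\sum_l\pm\sqrt{\lambda_l}\,u_l$ with independent signs. Then $|X|^2=\operatorname{tr}A$, $\mathbb E[XX^\top\mid A]=A$, and $\mathbb E|\langle X,v\rangle|^q\le C_q\mathbb E(v^\top Av)^{q/2}$. Jensen's inequality transfers the bounds from $XX^\top$ to $A$.

## 4. Proof of Theorem 1

The upper bound uses only the following property of $j$:
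$$d^{1+1/j}\sup_{|v|=1}\mathbb P(|\langle X,v\rangle|>\eta\sqrt d)\to0\qquad\text{for every }\eta>0.\tag{4.1}$$
It holds for $j=\lfloor q/(q-2)\rfloor$, because $1+1/j<q/2$. It holds for $j=1$ when the fourth powers are uniformly integrable. Having recorded (4.1), we may assume $q\le4$.

Replace $X$ by zero when $\big||X|^2/d-1\big|>\eta_d$, where $\eta_d\to0$ slowly. With probability tending to one the sample is unchanged. By Hölder's inequality, the new vector has $\|\Sigma-I\|\to0$. It also has $L_4^4=O(d^{2-q/2})=o(d)$.

### 4.1. The Marchenko–Pastur law

Fix $z=i\zeta$ with $\zeta>10(1+y)$. Put $x=X_1/\sqrt n$ and $G=(z-\widehat\Sigma)^{-1}$. Let $G'$ be the same resolvent with the term $xx^\top$ removed. For large $d$ we have $|x^\top G'x|\le1/2$, and
$$G-G'=\frac{G'xx^\top G'}{1-x^\top G'x}.$$
Thus $\mathbb E|u^\top(G-G')v|^2=O(L_4^4/n^2)=o(1/n)$ for unit $u,v$. Put $P=\mathbb EG$. By the Efron–Stein inequality, both $v^\top(G-P)v$ and $v^\top(G'-P)v$ tend to zero in $L^2$, uniformly in unit $v$.

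Taking expectations in $(z-\widehat\Sigma)G=I$ gives
$$zP=I+\mathbb E\frac{X_1X_1^\top G'}{1-x^\top G'x}=I+\mathbb E\Big[\frac{X_1X_1^\top}{1-x^\top Px}\Big]P+o(1)$$
in operator norm. Indeed, $\|\mathbb EG'-P\|\to0$, and changing the denominator alters $u^\top(\cdot)v$ by at most
$$4\big(\mathbb E|X_1^\top G'v|^2\big)^{1/2}\big(\mathbb E\langle X_1,u\rangle^2|x^\top(G'-P)x|^2\big)^{1/2}=o(1).$$
Here we condition on $G'$ in the first factor and on $X_1$ in the second.

The Cauchy transform $g=g(z)$ of the Marchenko–Pastur law satisfies
$$z=\frac1g+\frac1{1-yg}.\tag{4.2}$$
So $gI$ satisfies the same approximate equation as $P$. The map $P\mapsto\mathbb E[X_1X_1^\top/(1-x^\top Px)]P$ is $5$-Lipschitz on $\{\|P\|\le1/\zeta\}$. Since $|z|>10$, we get $\|P-gI\|\to0$. Hence
$$\sup_{|v|=1}\mathbb E|v^\top Gv-g|^2\to0\tag{4.3}$$
for every large $\zeta$.

It follows that the spectral measure in any deterministic direction converges in probability to the Marchenko–Pastur law. Averaging over a basis gives the same for the eigenvalue distribution. In particular, $\lambda_{\max}\ge(1+\sqrt y)^2-o(1)$ and $\lambda_{\min}\le(1-\sqrt y)_+^2+o(1)$ with probability tending to one.

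### 4.2. The smallest eigenvalue

Adding sample points increases $\sum_iX_iX_i^\top$. For both edges we may therefore use a Poisson number of points, with mean $n\pm n^{2/3}$. For a fixed $\theta>0$, let $\nu$ be the intensity of the points $x=\sqrt{\theta/d}\,X$. We must estimate $(y/\theta)\int xx^\top dN$.

With $c=(q-2)/4$, we have
$$|x|^2=\theta+o(1),\qquad\int xx^\top d\nu=\frac\theta yI+o(1),\qquad\rho^2=O(d),\qquad\omega^2+\pi(a)=O(d^{-2c})$$
for every fixed $a>0$. For $0\le f\le1$, Hölder's inequality gives
$$\Big\|\int f\,xx^\top d\nu\Big\|\le C\Big(\frac1d\int f\,d\nu\Big)^{1-2/q}.\tag{4.4}$$

Only $y<1$ needs proof. Apply Proposition 7 with $s=-1$, small $\varepsilon$ and large $k$. By (3.2) and (4.4), the matrix $\int_0^1\!\int(1-\chi)xx^\top d\nu\,dt$ tends to zero in norm, in probability. So (3.1) gives, with probability tending to one,
$$\frac y\theta\int xx^\top dN\succeq\frac y\theta\int\chi\,xx^\top dN\succeq\Big(\frac1{1+\theta}-\frac{(1+2\varepsilon)y}\theta-o(1)\Big)I.$$
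Take $\theta=\sqrt y/(1-\sqrt y)$ and let $\varepsilon\to0$. The limit is $(1-\sqrt y)^2$.

### 4.3. The largest eigenvalue

The number $\Lambda$ is the infimum of $y/\theta+1/(1-\theta)$ over
$$0<\theta<\min\{1/j,\ \sqrt y/(1+\sqrt y)\}.$$
Fix such a $\theta$. Choose $\gamma<1$ and an arbitrarily small $\delta>0$ with
$$\frac{(1+\delta)\theta^2}{y(1-(1+\delta)\theta)^2}<\gamma.$$
Define
$$\beta=\frac{1-j\theta}2,\qquad A=\frac2{1-\gamma},\qquad b=\frac{(1+1/\beta)^2}{1-\gamma},\qquad K_0^2=2A(1+b)^j.$$
Run the process of Section 2 with $s=1$ and $Q=B=I$. Use a Lipschitz cutoff such that

- $\chi=1$ if $x^\top Rx\le1-\beta$ and $|Rx|\le K_0$;
- $\chi=0$ if $x^\top Rx\ge1-\beta/2$ or $|Rx|\ge2K_0$.

Since $|x|^2=\theta+o(1)$, condition (2.1) holds with $K$ independent of $d$.

**Step 1: the barrier.** Let
$$T=1\wedge\inf\{t:\nu\{x:\tau_x\le t\}\ge d^{1-c}\}.$$
Take $t<T$. By (4.4), the points with $\tau_x\le t$ contribute $o(1)$ to the integral in (2.3) and to $\int w\,xx^\top d\nu$. Every other point satisfies
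$$x^\top R_tx\le(1+\delta)|x|^2,\qquad(1-\gamma t)|R_tx|^2\le(1+\delta)|x|^2.$$
By the choice of $\gamma$, condition (2.3) holds for large $d$.

Lemma 6 with large $k$ gives $\mathbb E\,\nu\{x:\tau_x\le T\}=O(d^{1-2c})$. By Markov's inequality, $T=1$ with probability tending to one. On that event, (2.2) gives
$$\frac y\theta\int\chi\,xx^\top dN\preceq\Big(\frac y\theta+\frac1{1-(1+\delta)\theta}+o(1)\Big)I.$$
It remains to show that, with probability tending to one, $\chi=1$ at every atom $(t_a,x_a)$ of $N$.

**Step 2: clusters and large jumps.** Fix a small $\eta>0$. Join two atoms by an edge if $|\langle x_a,x_{a'}\rangle|>\eta^2$. By (4.1), the expected number of trees on $j+1$ atoms is $O(d\,\pi(\eta^2)^j)=o(1)$. So we may assume that every connected component has at most $j$ atoms.

Call an atom $l$ *large for $v$* if $|x_l^\top R_{t_l-}v|>\eta$, and denote its jump by $J_l$. Fix $u,v$ of norm at most one. We claim that, with probability $1-O(d^{-3})$, the following hold for every $t\le T$ such that $|Ru|,|Rv|\le K_0$ on $[0,t)$:
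$$\Big|u^\top R_tv-\langle u,v\rangle-\sum_{\substack{t_l\le t\\ l\text{ large for }u\text{ or }v}}u^\top J_lv\Big|\le C_1\eta^2,\tag{4.5}$$
$$(1-\gamma)|R_tv|^2\le1+C_1\eta+\sum_{\substack{t_l\le t\\ l\text{ large for }v}}|R_{t_l}v|^2.\tag{4.6}$$
Here $C_1$ does not depend on $\eta$ or $d$.

To prove the claim, consider the martingale $u^\top R_tv$ and the supermartingale $(1-\gamma t)|R_tv|^2$ from Lemma 6, both stopped as indicated. Split their integrands into large and remaining parts. The large parts are bounded and supported on sets of $\nu$-measure at most $2\pi(\eta/K_0)$, so their compensators are $o(1)$. The remaining parts are bounded by $2\eta^2/\beta$ and $C\eta$, respectively. Both satisfy the variance bound in (2.4). Apply Lemma 5 with variance threshold $\omega$, at a level equal to $k$ times the jump bound. The failure probability is $O(d\,\omega^k)$, which is $O(d^{-3})$ for a large $k=k(q)$. This proves the claim.

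Adding an atom does not affect the process at earlier times. By the Mecke formula and a union bound, we may therefore assume that the claim holds for all $u=x_a$, $v=x_{a'}$ and $t<\min(t_a,t_{a'})$, including $a=a'$. The total failure probability is $O(1/d)$.

**Step 3: no atom is cut.** This step is deterministic. Call an atom $a$ *pending* at time $t$ if $t_a>t$. We claim that pending atoms always satisfy:

(i) $|x_a^\top R_tx_{a'}|\le\eta$ if $a$ and $a'$ lie in different components;

(ii) $|R_tx_a|\le K_0$;

(iii) $x_a^\top R_tx_a\le1-\beta$.

Suppose not, and let $t^*$ be the infimum of the failure times. Every atom $l$ arriving by time $t^*$ has $\chi=1$ and $w\le1/\beta$. For pending $a$, it satisfies $|x_l^\top R_{t_l-}x_a|\le1$, by (iii) and Cauchy–Schwarz. By (i), it can be large for $x_a$ only if it lies in the component of $a$.

We now prove (i)–(iii) with strict inequalities on $[0,t^*]$. We use the elementary fact that $m_i\le A'+b'\sum_{l<i}m_l$ for all $i\ge0$ implies $m_i\le A'(1+b')^i$.

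For (i), fix two components. Let $m_i$ be the supremum of $|x_a^\top R_tx_{a'}|$ over pending pairs with one atom in each, and over times $t\le t^*$ by which at most $i$ of their atoms have arrived. By (4.5),
$$m_i\le(1+C_1)\eta^2+\beta^{-1}\sum_{l<i}m_l.$$
There are at most $2j$ arrivals. Hence $m_i\le(1+C_1)(1+1/\beta)^{2j}\eta^2<\eta$ for small $\eta$.

For (ii), fix one component and define $m_i$ in the same way using $|R_tx_a|^2$. At an arrival $l$,
$$|R_{t_l}x_a|\le|R_{t_l-}x_a|+\beta^{-1}|R_{t_l-}x_l|.$$
If $C_1\eta\le1$, then (4.6) gives $m_i\le A+b\sum_{l<i}m_l$. Hence $m_i\le K_0^2/2$.

For (iii), let $Z_t=(1_{a=a'}-x_a^\top R_tx_{a'})$, indexed by the pending atoms of one component. Initially,
$$\lambda_{\min}(Z_0)\ge1-j\theta-o(1)=2\beta-o(1).$$
An arrival from this component replaces $Z$ by a Schur complement, which does not decrease the least eigenvalue of a positive definite matrix. Between such arrivals, each entry changes by at most $2C_1\eta^2$, by (4.5). Therefore
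$$\lambda_{\min}(Z_t)\ge2\beta-o(1)-2j^2C_1\eta^2>\beta$$
for small $\eta$ and large $d$.

By right continuity, these strict inequalities contradict the definition of $t^*$. So (ii) and (iii) always hold, and $\chi=1$ at every atom. Letting $\delta\to0$ and optimizing over $\theta$ proves part 2.

### 4.4. Sharpness

We may assume $(j-1)\sqrt y>1$, since otherwise part 3 follows from part 1. Let $m=\lceil d^{q/2-1}\rceil$, and let $U_1,\dots,U_m$ be independent Haar orthogonal matrices.

For a unit vector $v$, the quantity $(\sum_i\|U_iv\|_q^q)^{1/q}$ has mean $O(1)$. It is a $1$-Lipschitz function on a product of spheres, so it exceeds its mean by $t$ with probability at most $e^{-c'dt^2}$. A union bound over a $1/2$-net gives a realization with $\sup_{|v|=1}\sum_i\|U_iv\|_q^q=O(1)$. Fix it, and let $X$ be $\sqrt d$ times a uniformly chosen row of these matrices. Then $\Sigma=I$, $|X|^2=d$ and $L_q=O(1)$.

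Let $Z$ count the $j$-element sets of sample indices at which the same row is drawn. Since $j(q-2)\le q$,
$$\mathbb EZ=\binom nj(md)^{1-j}\gtrsim1.$$
Counting overlapping sets gives $\mathbb EZ^2\le(\mathbb EZ)^2+O(\mathbb EZ)$. By the Paley–Zygmund inequality, $Z\ge\mathbb EZ/2$ with probability bounded away from zero.

For such a set, $\widehat\Sigma=S'+j(d/n)vv^\top$, where $S'$ is built from the other samples and is independent of the unit vector $v$. Take $1/j<\theta<\sqrt y/(1+\sqrt y)$ and $z=y/\theta+1/(1-\theta)$. By (4.2), $g(z)=\theta/y$.

If $\lambda_{\max}(\widehat\Sigma)<z$, then $z-S'\succ0$ and $j(d/n)\,v^\top(z-S')^{-1}v<1$. This last event has probability $o(1)$ uniformly in $v$, because the spectral measure of $S'$ in direction $v$ converges by (4.3), and $jy\,g(z)=j\theta>1$. Hence
$$\mathbb E\,Z1_{\lambda_{\max}(\widehat\Sigma)<z}=o(\mathbb EZ).$$
It follows that $\lambda_{\max}(\widehat\Sigma)\ge z$ with probability bounded away from zero. Let $\theta\downarrow1/j$. ∎

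## 5. Tensors: proof of Theorem 3 for $p>2$

Write
$$\mathcal E(\psi)=\mathbb E\sup_{|v|\le1}\Big|\sum_i\big(\psi(\langle X_i,v\rangle)-\mathbb E\psi(\langle X,v\rangle)\big)\Big|.$$
In this section $G$ is an independent standard Gaussian vector, $g$ is an independent standard Gaussian variable, and suprema over $v$ are taken over the unit ball.

**Lemma 8.** Let $\psi\in C^2$ have compact support, and let $0<h\le1$. Let $H(x,u)\in[0,A^2]$ be a nondecreasing function of $|u|$ such that $\psi(u)^2+h^4|x|^4\psi''(u)^2\le H(x,u)$ for $x$ in the support of $X$. Then
$$\mathcal E(\psi)\lesssim h^{-1}\sqrt m+h^{-2}A,\qquad\text{where } m=n\sup_v\mathbb EH(X,\langle X,v+hG\rangle).$$

*Proof.* The Donsker–Varadhan variational formula gives, for $|v|\le1$,
$$\mathbb E_GF(v+\tau G)\le\frac1{2\tau^2}+\log\mathbb E_Ge^{F(\tau G)}.\tag{5.1}$$
Put $W=\sup_v\sum_i\mathbb E_GH(X_i,\langle X_i,v+hG\rangle)$. Apply (5.1) with $\tau=h$ to
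$$F(\vartheta)=A^{-2}\sum_i\big(H(X_i,\langle X_i,\vartheta\rangle)-2\mathbb EH(X,\langle X,\vartheta\rangle)\big).$$
Since $e^u\le1+2u$ on $[0,1]$, we have $\mathbb Ee^{F(\vartheta)}\le1$. Hence $\mathbb EW\le2m+A^2/(2h^2)$.

Next let $\epsilon_i$ be independent signs, and let $f_i$ be bounded functions. Apply (5.1) to $\sum_i(\pm\lambda\epsilon_if_i-\lambda^2f_i^2/2)$ and optimize over $\lambda$. For $\tau\le1$, this gives
$$\mathbb E_\epsilon\sup_v\Big|\sum_i\epsilon_i\mathbb E_Gf_i(v+\tau G)\Big|\le\frac2\tau\sup_v\Big(\sum_i\mathbb E_Gf_i(v+\tau G)^2\Big)^{1/2}.\tag{5.2}$$
By the heat equation,
$$\psi(\langle x,v\rangle)=\mathbb E_G\psi(\langle x,v+hG\rangle)-\int_0^h\tau|x|^2\,\mathbb E_G\psi''(\langle x,v+\tau G\rangle)\,d\tau.$$
For $\tau\le h$, monotonicity of $H$ and symmetry of $G$ give
$$\mathbb E_GH(x,\langle x,v+\tau G\rangle)\le2\,\mathbb E_GH(x,\langle x,v+hG\rangle).$$
Applying (5.2) to each term, conditionally on the sample, yields
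$$\mathbb E_\epsilon\sup_v\Big|\sum_i\epsilon_i\psi(\langle X_i,v\rangle)\Big|\le\frac{2\sqrt W}h+\int_0^h\tau\cdot\frac2\tau\cdot\frac{\sqrt{2W}}{h^2}\,d\tau\le\frac{5\sqrt W}h.$$
Symmetrization completes the proof. ∎

Assume now that $|X|\le M$ with $M\ge1$. Fix a smooth function $0\le\zeta\le1$ that equals $1$ on $[-1,1]$ and vanishes outside $[-2,2]$. Put $\phi_t(u)=\phi(u)\zeta(u/t)$. For $h\le t/M\le1$, Lemma 8 gives
$$\mathcal E(\phi_{2t}-\phi_t)\lesssim t^p\Big(h^{-1}\big(n\sup_v\mathbb P(|\langle X,v+hG\rangle|>t)\big)^{1/2}+h^{-2}\Big),\tag{5.3}$$
$$\mathcal E(\phi_t)\lesssim h^{-1}\Big(n\sup_v\mathbb E\big[(|\langle X,v\rangle|\wedge t)^{2p}+(h|X|)^{2p}\big]\Big)^{1/2}+h^{-2}t^p.\tag{5.4}$$
For (5.3), take $H=Ct^{2p}1_{|u|>t}$. For (5.4), use $|\phi_t''(u)|\lesssim(|u|\wedge t)^{p-2}$ and Young's inequality, and take $H=C((|u|\wedge t)^{2p}+(h|x|)^{2p})$.

**Lemma 9.** Put $\lambda=n\sup_v\mathbb P(|\langle X,v\rangle|>T^2/(2M))$. If $n\mathbb P(|X|>T)\le M^C$ and $\lambda\le CM^{-c}$ for some $C,c>0$, then $\mathcal E(\phi-\phi_T)\lesssim_{C,c}M^p$.

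*Proof.* Form a graph on the indices with $|X_i|>T$, joining $i$ and $l$ if $|\langle X_i,X_l\rangle|>T^2/2$. Its maximum degree $D$ satisfies $\mathbb P(D\ge k)\le M^C\lambda^k/k!$. For $k\ge C/c$ this is at most $C^k/k!$, so $\mathbb ED=O(1)$.

Given $v$, put $a_i=\langle X_i,v\rangle1_{|\langle X_i,v\rangle|>T}$ and $S=\sum_ia_i^2$. Then $S=\langle\sum_ia_iX_i,v\rangle$ and $T\sum_i|a_i|\le S$. Therefore
$$S^2\le\Big|\sum_ia_iX_i\Big|^2\le(D+1)M^2S+\frac{T^2}2\Big(\sum_i|a_i|\Big)^2\le(D+1)M^2S+\frac{S^2}2.$$
Hence $\sum_i|a_i|^p\le M^{p-2}S\le2(D+1)M^p$ for all $v$. This gives $\mathcal E(\phi-\phi_T)\le4M^p\,\mathbb E(D+1)$. ∎

**Proof of (a).** Normalize $L_q=1$, so that $M\ge1$. Choose $\eta>0$ so small that, with $\beta=2\eta/(p-2+2\eta)$,
$$2p-2+4\eta<q(1-2\beta).$$
For $t=1,2,4,\dots$ not exceeding $M$, take $h=t^{1-\eta}/M$. Then
$$\mathbb P(|\langle X,v+hG\rangle|>t)\le(2/t)^q+\mathbb P(|g|>t^\eta/2)\lesssim t^{-q}.$$
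Use (5.4) at $t=1$ and sum (5.3). For every power of two $T\in[1,2M)$,
$$\mathcal E(\phi_T)\lesssim\sum_{t=1,2,4,\dots,T}\big(M\sqrt n\,t^{p-1+\eta-q/2}+M^2t^{p-2+2\eta}\big)\lesssim M\sqrt n+M^2T^{p-2+2\eta}.$$

If $n\ge M^{2p-2+4\eta}$, take $T\in[M,2M)$. Then $\mathcal E(\phi)=\mathcal E(\phi_T)\lesssim M\sqrt n$.

Otherwise take $T\in[M^{1-\beta},2M^{1-\beta})$. Then $\mathcal E(\phi_T)\lesssim M\sqrt n+M^p$. Since $\lambda\lesssim nM^{-q(1-2\beta)}\le M^{-c}$, Lemma 9 bounds the remainder. ∎

**Proof of (b).** Apply (a) with exponent $q'=2(p-1)q/p>2p-2$. Since $L_{q'}^{q'}\le L_q^qM^{q'-q}$, we have $L_{q'}^{p-1}M\le(L_qM)^{p/2}$. ∎

**Proof of (c).** We may assume $0<L_{2p}<\infty$ and normalize $nL_{2p}^{2p}=1$. Define $M\ge1$ by
$$M^p=(n\mathbb E|X|^{2p})^{1/(2p)}+2\,\mathbb E\max_i|X_i|^p.$$
We must show that $\mathcal E(\phi)\lesssim M^p$. By (3.4), we may assume $|X|\le M$. We also have $n\mathbb E|X|^{2p}\le M^{2p^2}$.

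Inequality (5.4) with $t=1/M$ and $h=M^{-p}$ gives $\mathcal E(\phi_{1/M})\lesssim M^p$.

Put $\eta=(p-2)/8$, and choose $T=2^l/M\in[M^{3/4},2M^{3/4})$. For $t=2^i/M$ with $0\le i<l$, take $h=tM^{-1-\eta}$. Markov's inequality with a large exponent $k=k(p)\ge2p$ gives
$$n\,\mathbb P(|\langle X,v+hG\rangle|>t)\le(2/t)^{2p}+C_kM^{2p^2-\eta k}\lesssim t^{-2p}.$$
By (5.3),
$$\mathcal E(\phi_T-\phi_{1/M})\lesssim\sum_t\big(M^{1+\eta}/t+M^{2+2\eta}t^{p-2}\big)\lesssim M^{2+\eta}+M^{2+2\eta+3(p-2)/4}\lesssim M^p.$$
Finally, $n\mathbb P(|X|>T)\le M^{2p^2}$ and $\lambda\le(2M/T^2)^{2p}\lesssim M^{-p}$, so Lemma 9 applies. ∎

**Sharpness of the thresholds, for all $p\ge2$.** Let $X=\sqrt d\,e_i$ with probability $d^{-q/2}$ for each $i\le d$, and let $X=0$ otherwise. Then $L_q=1$ and $M=\sqrt d$.

For $q=2p-2$, test the directions $v=e_i$. The central limit theorem and Sudakov's inequality give
$$\liminf_{n\to\infty}\sqrt n\,\mathrm{Err}_p\gtrsim\sqrt{d\log d},$$
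whereas (a) would give $O(\sqrt d)$.

For $q=p$, take $n=\lceil Ad^{p/2}\rceil$ with $A$ fixed. As $d\to\infty$, some direction $e_i$ is missed with probability tending to one. Thus $\mathrm{Err}_p\ge1-o(1)$, which contradicts the bound in (b) for large $A$. ∎

## References

[A] I. Aden-Ali, On the injective norm of sums of random tensors and the moments of Gaussian chaoses, arXiv:2503.10580.

[ACS] O. Al-Ghattas, J. Chen, D. Sanz-Alonso, Sharp concentration of simple random tensors, *Inf. Inference* 14 (2025).

[ALPT] R. Adamczak, A. Litvak, A. Pajor, N. Tomczak-Jaegermann, Quantitative estimates of the convergence of the empirical covariance matrix in log-concave ensembles, *J. Amer. Math. Soc.* 23 (2010).

[AV] P. Abdalla, R. Vershynin, On the dimension-free concentration of simple tensors via matrix deviation, *J. Theoret. Probab.* 39 (2026).

[AZ] P. Abdalla, N. Zhivotovskiy, Covariance estimation: optimal dimension-free guarantees for adversarial corruption and heavy tails, *J. Eur. Math. Soc.* 28 (2026).

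[BSS] J. Batson, D. Spielman, N. Srivastava, Twice-Ramanujan sparsifiers, *SIAM J. Comput.* 41 (2012).

[BvH] T. Brailovskaya, R. van Handel, Universality and sharp matrix concentration inequalities, *Geom. Funct. Anal.* 34 (2024).

[BY] Z. Bai, Y. Yin, Limit of the smallest eigenvalue of a large dimensional sample covariance matrix, *Ann. Probab.* 21 (1993).

[CL] G. Chen, X. Lyu, Tracy–Widom law for sample covariance matrices under quadratic form concentration, arXiv:2610.41416.

[CT] D. Chafaï, K. Tikhomirov, On the convergence of the extremal eigenvalues of empirical covariance matrices with dependence, arXiv:1509.02231.

[GR] O. Guédon, M. Rudelson, $L_p$-moments of random vectors via majorizing measures, *Adv. Math.* 208 (2007).

[JMSW] M. Jirak, S. Minsker, Y. Shen, M. Wahl, Concentration and moment inequalities for sums of independent heavy-tailed random matrices, arXiv:2407.12948.

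[KL] V. Koltchinskii, K. Lounici, Concentration inequalities and moment bounds for sample covariance operators, *Bernoulli* 23 (2017).

[L] F. Lehner, Computing norms of free operators with matrix coefficients, *Amer. J. Math.* 121 (1999).

[LLLXZ] Y. Li, Z. Lin, Y. Liu, J. Xie, H. Zhao, Staircase phase transitions for the extreme eigenvalues of heavy-tailed sample correlation matrices, arXiv:2610.06731.

[MM] R. Ma, T. Misiakiewicz, The anisotropic local law for sample covariance matrices under quadratic-form concentration, arXiv:2609.09440.

[R] M. Rudelson, Random vectors in the isotropic position, *J. Funct. Anal.* 164 (1999).

[SV] N. Srivastava, R. Vershynin, Covariance estimation for distributions with $2+\varepsilon$ moments, *Ann. Probab.* 41 (2013).

[SW] P. von Soosten, S. Warzel, Random characteristics for Wigner matrices, *Electron. Commun. Probab.* 24 (2019).

[T] K. Tikhomirov, Sample covariance matrices of heavy-tailed distributions, arXiv:1606.03557.

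[V1] R. Vershynin, Approximating the moments of marginals of high-dimensional distributions, *Ann. Probab.* 39 (2011).

[V2] R. Vershynin, How close is the sample covariance matrix to the actual covariance matrix?, arXiv:1004.3484.

[YBK] Y. Yin, Z. Bai, P. Krishnaiah, On the limit of the largest eigenvalue of the large dimensional sample covariance matrix, *Probab. Theory Related Fields* 78 (1988).

[Z] N. Zhivotovskiy, Dimension-free bounds for sums of independent matrices and simple tensors via the variational principle, *Electron. J. Probab.* 29 (2024).
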